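\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Rn}{{\mathbb R^n}}
\newcommand{\eps}{\varepsilon}
\newcommand{\K}{\mathcal K}
\newcommand{\A}{\mathcal A}
\newcommand{\V}{\mathcal V}
\newcommand{\Lc}{L^\infty_c(W)}
\newcommand{\gm}{\mathbf g}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title[The Calder\'on problem for the fractional $p$-Laplacian]{The Calder\'on problem for the fractional $p$-Laplacian\\ and for anisotropic nonlocal kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

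\begin{document}

\begin{abstract}
The Calder\'on problem asks whether the coefficients of an equation can be recovered from measurements taken outside the region where it holds. For the fractional Laplacian the answer is known to be positive. For the fractional $p$-Laplacian, global uniqueness was available only for real analytic coefficients. We prove that, for all $n\ge1$, $s\in(0,1)$ and $p\in(1,\infty)\setminus\{2\}$, measurements on an arbitrary exterior open set determine a bounded measurable conductivity and a nonnegative bounded potential. With measurements on the whole exterior, every isotropic kernel, and also a generic measurable kernel, is determined among all measurable kernels up to a bi-Lipschitz change of variables. This last statement is false for $p=2$. For $p>2$ we also recover a smooth Riemannian metric. The proofs rest on limits of concentrating and oscillating exterior data.
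\end{abstract}
\maketitle

\section{Introduction}

A classical question of Calder\'on \cite{Cal} is whether the conductivity $\gamma$ in the equation $\operatorname{div}(\gamma\nabla u)=0$ is determined by the voltages and currents on the boundary of a domain. Affirmative answers were given in \cite{SU} for smooth $\gamma$ in dimension at least three, and in \cite{AP} for bounded measurable $\gamma$ in the plane. For anisotropic conductivities one can only hope for uniqueness up to a change of variables fixing the boundary. Salo and Zhong \cite{SZ} raised the same question for the weighted $p$-Laplacian and recovered $\gamma$ on the boundary. Interior results were obtained later in \cite{CF}.

The nonlocal theory began with Ghosh, Salo and Uhlmann \cite{GSU}, who recovered the potential in $(-\Delta)^su+qu=0$ from exterior measurements on arbitrary open sets. Their main tool is a Runge approximation property, related to the theorem of Dipierro, Savin and Valdinoci \cite{DSV} on the local density of $s$-harmonic functions. Fractional conductivities with some Sobolev regularity are treated in \cite{Covi,CRZ,RZ}, and fractional powers of Laplace--Beltrami operators in \cite{FGKRSU}. These works all concern linear equations.

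In this paper we deal with the problem that is both nonlocal and nonlinear. Let $n\ge1$, $s\in(0,1)$, $p\in(1,\infty)$ and $J(t):=|t|^{p-2}t$. Let $\Omega\subset\Rn$ be a nonempty bounded open set, and $\Omega_e:=\Rn\setminus\overline\Omega$. We denote by $\K$ the set of symmetric Borel kernels such that, for some $C\geq1$,
\[
C^{-1}\le |x-y|^{n+sp}K(x,y)\le C .
\]
A \emph{potential} is a nonnegative function $q\in L^\infty(\Omega)$. We consider the problem
\begin{equation}\label{eq}
\mathrm{P.V.}\int_\Rn J\big(u(x)-u(y)\big)K(x,y)\,dy+q(x)J(u(x))=0\ \text{ in }\Omega,\qquad u=g\ \text{ in }\Rn\setminus\Omega .
\end{equation}
For $K=|x-y|^{-n-sp}$ the integral is the fractional $p$-Laplacian $(-\Delta)^s_pu(x)$. Let $X$ be the closure of $C^\infty_c(\Omega)$ in $W^{s,p}(\Rn)$. For $g\in C_c^\infty(\Omega_e)$, the weak solution $u_g$ of \eqref{eq} is the unique minimizer on $g+X$ of
\[
E(u):=\frac1{2p}\iint_{\R^{2n}}|u(x)-u(y)|^pK(x,y)\,dx\,dy+\frac1p\int_\Omega q|u|^p\,dx .
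\]
The measurements are encoded in the Dirichlet-to-Neumann map
\[
\langle\Lambda g,h\rangle:=\langle E'(u_g),h\rangle,\qquad g,h\in C_c^\infty(\Omega_e).
\]
When two pairs $(K_1,q_1)$ and $(K_2,q_2)$ are compared, every object attached to them carries the corresponding index. We say that \emph{$\Lambda_1=\Lambda_2$ on $W$}, where $W\subset\Omega_e$ is a nonempty open set, if $\langle\Lambda_1g,h\rangle=\langle\Lambda_2g,h\rangle$ for all $g,h\in C_c^\infty(W)$.

The inverse problem for $p\ne2$ was introduced by Kar, Lin and Zimmermann \cite{KLZ}. Under a continuity assumption they recovered the diagonal values of the coefficient $|x-y|^{n+sp}K(x,y)$ inside $W$, and they deduced global uniqueness for real analytic coefficients. To the best of our knowledge, global uniqueness has remained open even for smooth conductivities. The linear proofs do not carry over, since the solutions do not form a vector space and no reduction to a Schr\"odinger equation is available. Unique continuation for $(-\Delta)^s_p$ is itself only partly understood, see \cite{Grube}. Our first result solves the isotropic problem with no regularity assumption.

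\medskip
\textbf{Main result 1.} \emph{Let $p\neq2$ and $K_j(x,y)=\sqrt{\gamma_j(x)\gamma_j(y)}\,|x-y|^{-n-sp}$, where $\gamma_1,\gamma_2$ are measurable and lie between two positive constants. If $\Lambda_1=\Lambda_2$ on some nonempty open set $W\subset\Omega_e$, then $\gamma_1=\gamma_2$ a.e.\ in $\Rn$ and $q_1=q_2$ a.e.\ in $\Omega$.}
\medskip

This is Theorem \ref{iso}. The method can be illustrated by an idea of Bucur and Squassina \cite{BS}. For $p\ge2$, they characterized the viscosity solutions of $(-\Delta)^s_pu=0$ by an asymptotic mean value formula whose weights depend on $u$ itself. Disregarding the truncation of the kernel near $x$, their formula reads
\begin{equation}\label{mean}
u(x)=\frac{\int|u(x)-u(y)|^{p-2}\,u(y)\,K(x,y)\,dy}{\int|u(x)-u(y)|^{p-2}\,K(x,y)\,dy}.
\end{equation}
Thus, for $p\ne 2$, whoever chooses the exterior datum also chooses part of the weights. A datum equal to a large number $t$ on a small fraction $\theta$ of a set contributes about $\theta t^{p-1}$ to the numerator and $\theta t^{p-2}$ to the denominator. Tall and thin spikes therefore act on the numerator alone. Rapid changes of sign do the opposite, since their leading contributions to the numerator cancel. The two parts of the mean can be tuned independently, whereas for $p=2$ the denominator cannot be moved at all. Proposition \ref{relax} makes this rigorous at the level of energies. We then expand in the amplitude of the datum, where \cite{BS} expands in the radius. A by-product is the Runge approximation property for \eqref{eq}, in Theorem \ref{runge}.

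\medskip

The second part of the paper concerns kernels with no structure. If $\Psi$ is a bi-Lipschitz homeomorphism of $\Rn$ equal to the identity outside $\Omega$, then the pairs related by
\begin{equation}\label{gauge}
K_2(x,y)=\rho(x)\rho(y)K_1(\Psi(x),\Psi(y)),\qquad q_2=\rho\cdot(q_1\circ\Psi),\qquad \rho=|\det D\Psi|,
\end{equation}
give the same measurements. The anisotropic problem is to decide whether this is the only obstruction. Let $\Lc$ be the space of bounded measurable functions with compact support in $W$, and put
\[
Tb(x):=\int_WK(x,y)b(y)\,dy\quad(x\in\Omega),\qquad T^*v(y):=\int_\Omega K(x,y)v(x)\,dx\quad(y\in W).
\]
We call $K$ \emph{antilocal on $W$} if $T(\Lc)$ is dense in $L^r(\Omega)$ for every $r\in[1,\infty)$. This is a linear condition, and it places no restriction on the values of $K$ in $\Omega\times\Omega$. By Proposition \ref{generic}, it holds for all the kernels in Main result 1 and for a residual subset of $\K$.

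\medskip
\textbf{Main result 2.} \emph{Let $p\ne2$ and let $\Omega$ have Lipschitz boundary. Let $K_1\in\K$ be antilocal on $\Omega_e$, and let $K_2\in\K$ be arbitrary. Then $\Lambda_1=\Lambda_2$ on $\Omega_e$ if and only if \eqref{gauge} holds a.e.\ for a bi-Lipschitz homeomorphism $\Psi$ of $\Rn$ equal to the identity outside $\Omega$.}
\medskip

This is Theorem \ref{aniso}. In particular, any measurable kernel that cannot be distinguished from that of $(-\Delta)^s_p$ by exterior measurements is obtained from it by a change of variables. Remark \ref{linear} shows that this fails for $p=2$. The contrast resembles the one between the isometries of $L^p$ and those of $L^2$, and our use of power series in the proof is modelled on that theory \cite{Lam,Rud}.

For $p>2$ a version of \eqref{mean} with prescribed weights emerges in a limit. This allows us to treat geometric kernels without knowing whether they are antilocal. To a Riemannian metric $\gm$ on $\Rn$ with distance $d_\gm$ we attach the kernel
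\[
K_\gm(x,y):=\sqrt{\det\gm(x)\det\gm(y)}\;d_\gm(x,y)^{-n-sp}.
\]

\medskip
\textbf{Main result 3.} \emph{Let $p>2$ and let $\Omega$ have Lipschitz boundary. A smooth metric $\gm$, uniformly equivalent to the Euclidean one and known in $\Omega_e$, is determined by the Dirichlet-to-Neumann map of $K_\gm$ up to a diffeomorphism equal to the identity outside $\Omega$.}
\medskip

The precise statement is Theorem \ref{riem}. We do not know whether Main result 2 holds when neither kernel is antilocal, or whether Main result 3 holds for $p\le2$.

The paper is organized as follows. Section \ref{sec2} describes the limits of exterior data and contains the isotropic result. Section \ref{sec3} is devoted to anisotropic kernels. Appendix \ref{app} collects some elementary facts on antilocality and on the boundedness of solutions.

\section{The fractional $p$-conductivity equation}\label{sec2}

\subsection{Limits of exterior data}
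Fix a nonempty open set $W\subset\Omega_e$. Functions on $\Omega$ or on $W$ are extended by zero. We use the following standard facts, see e.g.\ \cite{DPV}. The functional $E^{1/p}$ is an equivalent, uniformly convex norm on $X$. The space $X$ embeds compactly in $L^p(\Omega)$, and continuously in $L^{p_*}(\Omega)$ for some $p_*>p$. It is stable under multiplication by test functions and under composition with Lipschitz functions vanishing at $0$.

We set
\[
F(a,t):=\frac{|a-t|^p-|a|^p-|t|^p}{p},\qquad I(v,w):=\iint_{\R^{2n}}F\big(v(x),w(y)\big)K(x,y)\,dx\,dy .
\]
If $v,w\in W^{s,p}(\Rn)$ and $vw=0$ a.e., a pointwise comparison of the integrands gives
\begin{equation}\label{split}
E(v+w)=E(v)+E(w)+I(v,w),\qquad \langle E'(v),w\rangle=-\iint_{\R^{2n}} w(x)J(v(y))K(x,y)\,dx\,dy ,
\end{equation}
with absolutely convergent integrals.

Since $F(a,0)=F(0,t)=0$, the quantity $I(v,g)$ is also defined for $v\in L^p(\Omega)$ and $g\in\Lc$. Let $D\subset W$ be a compact set of positive measure containing $\supp g$, and let $E_D\geq 0$ be defined as $E$, with the double integral restricted to $(\Rn\setminus D)^2$. For $v\in X$ we have
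\begin{equation}\label{convex}
E(v)+I(v,g)=E_D(v)+\frac1p\int_\Omega\int_D\big(|v(x)-g(y)|^p-|g(y)|^p\big)K(x,y)\,dy\,dx ,
\end{equation}
so this functional is strictly convex.

By homogeneity, $|J(a-t)-J(a)|\le\eps|a|^{p-1}+C_\eps|t|^{p-1}$ for every $\eps>0$. Hence, if $0\le\theta(y)\le1$, the functional $H(v)=\iint\theta(y)F(v(x),g(y))K\,dx\,dy$ satisfies
\begin{equation}\label{lip}
H(0)=0,\qquad |H(v)-H(w)|\le\int_\Omega\big(C_\eps+\eps|v|^{p-1}+\eps|w|^{p-1}\big)|v-w|\,dx\quad\text{for all }\eps>0 .
\end{equation}
Here $C_\eps$ depends on $\theta$ and $g$ only through $D$ and an upper bound for $\int\theta|g|^{p-1}$. For $g,h,b\in\Lc$ we may therefore define
\[
G^{g,h}(v):=E(v)+\tfrac12I(v,g)+\tfrac12I(v,h),\qquad m(g,h,b):=\min_{v\in X}\Big(G^{g,h}(v)-\int_\Omega v\,Tb\,dx\Big),
\]
and the minimizer is unique. For $g=h=0$ we call it $v_b$. It solves $E'(v_b)=Tb$, and it is bounded by Lemma \ref{bounded}. For $g\in C_c^\infty(W)$, testing the equation with $u_g-g$ and using \eqref{split}, we get
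\begin{equation}\label{DN}
\tfrac1p\langle\Lambda g,g\rangle=E(u_g)=E(g)+m(g,g,0).
\end{equation}

\begin{lemma}\label{stab}
Let $H_k$ and $H$ satisfy \eqref{lip} with constants independent of $k$, and let $H_k(v)\to H(v)$ for every bounded $v$. Then $\min_X(E+H_k)\to\min_X(E+H)$. If $E+H$ is strictly convex, the minimizers converge in $X$.
\end{lemma}

\begin{proof}
The functionals $E+H_k$ are coercive, uniformly in $k$. The $H_k$ are equi-Lipschitz on bounded subsets of $L^p(\Omega)$. So they converge to $H$ uniformly on compact subsets of $L^p(\Omega)$, and in particular on bounded subsets of $X$. It follows that the minima converge, and that the minimizers $v_k$ form a minimizing sequence for $E+H$. If $v$ is the only minimizer of $E+H$, then $v_k\rightharpoonup v$ and $E(v_k)\to E(v)$. Uniform convexity gives $v_k\to v$.
\end{proof}

The next result shows that all the problems defining $m(g,h,b)$ are limits of actual experiments.

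\begin{proposition}\label{relax}
Let $(K_1,q_1)$, $(K_2,q_2)$ and $g,h,b\in\Lc$ be given. There are $g_k\in C_c^\infty(W)$ such that
\[
m_j(g_k,g_k,0)\to m_j(g,h,b)\qquad\text{for }j=1,2,
\]
and the corresponding minimizers converge in $X$.
\end{proposition}

\begin{proof}
Let $D\subset W$ be a compact set containing the three supports. We make three successive approximations, none of which depends on the kernel, and we apply Lemma \ref{stab} to each. Let $v$ be bounded.

First, for large $t>0$ put $\theta:=t^{1-p}|b|\le1$ and
\[
H_t(v):=\iint\Big[\frac{1-\theta(y)}2\Big(F(v(x),g(y))+F(v(x),h(y))\Big)+\theta(y)F\big(v(x),t\sgn b(y)\big)\Big]K\,dx\,dy .
\]
Since $\theta t^{p-1}=|b|$, the estimate \eqref{lip} holds uniformly in $t$. For bounded $a$ we have $F(a,\pm t)=\mp a\,t^{p-1}+O(t^{p-2}+1)$. Hence
\[
H_t(v)\to\tfrac12I(v,g)+\tfrac12I(v,h)-\int_\Omega v\,Tb\,dx\qquad\text{as }t\to\infty .
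\]

Second, fix $t$. Dividing the part of $D$ in each dyadic cube of side $2^{-k}$ in the appropriate proportions, we find partitions of $D$ into three sets whose indicator functions converge weakly$^*$ in $L^\infty(D)$ to $\frac{1-\theta}2$, $\frac{1-\theta}2$ and $\theta$. Let $\tilde g_k$ be equal to $g$, $h$ and $t\sgn b$ on these sets, respectively. The $\tilde g_k$ are uniformly bounded, and $I(v,\tilde g_k)\to H_t(v)$.

Third, each $\tilde g_k$ is the a.e.\ limit of uniformly bounded smooth functions supported in a fixed compact subset of $W$, and $I(v,\cdot)$ passes to this limit by dominated convergence. A diagonal choice concludes the proof.
\end{proof}

\begin{theorem}\label{runge}
Let $p\in(1,\infty)$ and let $K$ be antilocal on $W$. For every $f\in X\cap L^\infty$ and $r<\infty$ there are $b_k\in\Lc$ such that $v_{b_k}\to f$ in $X$ and in $L^r(\Omega)$. Moreover, $\{u_g-g:\ g\in C_c^\infty(W)\}$ is dense in $X$.
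\end{theorem}

\begin{proof}
Let $f_\lambda$ minimize $E(v)+\lambda\int_\Omega|v-f|^p$ on $X$. Truncation decreases both terms, so $|f_\lambda|\le\|f\|_\infty$. Comparison with $f$ gives $E(f_\lambda)\le E(f)$, and $f_\lambda\to f$ in $L^p$ as $\lambda\to\infty$. Thus $f_\lambda\to f$ in $X$ and in $L^r$, and it is enough to approximate a fixed $f_\lambda$.

We have $E'(f_\lambda)=\lambda pJ(f-f_\lambda)\in L^\infty(\Omega)$. Choose $b_k$ with $Tb_k\to E'(f_\lambda)$ in $L^{r_0}(\Omega)$, where $r_0>p'$ is the exponent of Lemma \ref{bounded}. Then $v_{b_k}\to f_\lambda$ in $X$, by the argument that ends the proof of Lemma \ref{stab}. The $v_{b_k}$ are uniformly bounded by Lemma \ref{bounded}, so they also converge in $L^r$. The last assertion follows from Proposition \ref{relax} with $g=h=0$.
\end{proof}

\subsection{Recovering the coefficients}
The measurements give only the sum of the two terms on the right of \eqref{DN}. For $p\ne2$, oscillating data separate them. We put
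\[
\kappa(y):=\int_{\Rn\setminus W}K(y,z)\,dz,\qquad y\in W,
\]
which is locally bounded in $W$.

\begin{proposition}\label{ext}
Let $p\ne2$ and $K_1,K_2\in\K$. If $\Lambda_1=\Lambda_2$ on $W$, then $K_1=K_2$ a.e.\ in $W\times W$, $\kappa_1=\kappa_2$ a.e.\ in $W$, and
\begin{equation}\label{meq}
m_1(g,h,b)=m_2(g,h,b)\qquad\text{for all }g,h,b\in\Lc .
\end{equation}
\end{proposition}

\begin{proof}
For $\varphi\in C_c^\infty(W)$ let $\varphi_k(y):=\varphi(y)\cos(ky_1)$. By the Riemann--Lebesgue lemma for periodic functions, for every bounded $v$,
\[
I_j(v,\varphi_k)\to H_j(v):=\frac1{2\pi}\int_0^{2\pi}I_j(v,\varphi\cos\alpha)\,d\alpha .
\]
The functional $E_j+H_j$ is convex, even and zero at the origin, so its minimum is $0$. Lemma \ref{stab} and \eqref{DN} yield
\begin{equation}\label{osc}
E_1(\varphi_k)-E_2(\varphi_k)\to0 .
\end{equation}
Apply this to $\varphi$, $\psi$ and $\varphi+\psi$, where $\varphi$ and $\psi$ have disjoint supports. By \eqref{split}, we have $I_1(\varphi_k,\psi_k)-I_2(\varphi_k,\psi_k)\to0$, that is,
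\[
\iint\overline F\big(\varphi(y),\psi(z)\big)(K_1-K_2)(y,z)\,dy\,dz=0,\qquad \overline F(a,t):=\frac1{4\pi^2}\int_0^{2\pi}\!\!\int_0^{2\pi}F(a\cos\alpha,t\cos\beta)\,d\alpha\,d\beta .
\]
If $p>2$ and $at\ne0$, then
\begin{equation}\label{clark}
\tfrac12\big(|a+t|^p+|a-t|^p\big)\ge(a^2+t^2)^{p/2}>|a|^p+|t|^p ,
\end{equation}
and both inequalities are reversed if $p<2$. Hence $\overline F(1,1)\ne0$. Letting $\varphi$ and $\psi$ increase to the indicator functions of two open cubes with disjoint closures in $W$, we see that $K_1-K_2$ has zero integral on their product. Thus $K_1=K_2$ a.e.\ in $W\times W$.

It follows that $E_1(g)-E_2(g)=\frac1p\int_W|g|^p(\kappa_1-\kappa_2)$ for $g\in C_c^\infty(W)$. Now \eqref{osc} gives $\int_W|\varphi|^p(\kappa_1-\kappa_2)=0$ for every $\varphi$, so $\kappa_1=\kappa_2$. Therefore $E_1(g)=E_2(g)$, and by \eqref{DN} also $m_1(g,g,0)=m_2(g,g,0)$, for all $g\in C_c^\infty(W)$. Proposition \ref{relax} gives \eqref{meq}.
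\end{proof}

We shall use \eqref{meq} in the following dual form.

\begin{proposition}\label{dual}
Under the assumptions of Proposition \ref{ext}, for all $g,h\in\Lc$ and $\ell\in L^1_{\rm loc}(W)$,
\[
\inf\big\{G_1^{g,h}(v):\ v\in X,\ T_1^*v=\ell\big\}=\inf\big\{G_2^{g,h}(w):\ w\in X,\ T_2^*w=\ell\big\}.
\]
The infima are attained when they are finite.
\end{proposition}

\begin{proof}
Call the two sides $\phi_1(\ell)$ and $\phi_2(\ell)$, and give $L^1_{\rm loc}(W)$ the weak topology induced by $\Lc$. The sublevel sets of $G_j^{g,h}$ are weakly compact and $T_j^*$ is weakly continuous. So finite infima are attained, and the sublevel sets of $\phi_j$ are compact. Thus $\phi_j$ is proper, convex and lower semicontinuous. Its Legendre transform is $b\mapsto-m_j(g,h,b)$. The claim follows from \eqref{meq} and the Fenchel--Moreau theorem.
\end{proof}

\begin{theorem}\label{iso}
Let $p\ne2$, let $\gamma_j,1/\gamma_j\in L^\infty(\Rn)$ be positive, and let
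\[
K_j(x,y)=\sqrt{\gamma_j(x)\gamma_j(y)}\,|x-y|^{-n-sp},\qquad j=1,2.
\]
Let $q_1,q_2$ be potentials. If $\Lambda_1=\Lambda_2$ on $W$, then $\gamma_1=\gamma_2$ a.e.\ in $\Rn$ and $q_1=q_2$ a.e.\ in $\Omega$.
\end{theorem}

\begin{proof}
By Proposition \ref{ext}, $\gamma_1(y)\gamma_1(z)=\gamma_2(y)\gamma_2(z)$ for a.e.\ $(y,z)\in W\times W$. So $\gamma_1/\gamma_2$ is a.e.\ constant in $W$, and the constant is $1$. The equality $\kappa_1=\kappa_2$ then reads
\[
\int_{\Rn\setminus W}\frac{\sqrt{\gamma_1(z)}-\sqrt{\gamma_2(z)}}{|y-z|^{n+sp}}\,dz=0\qquad\text{for }y\in W .
\]
Lemma \ref{riesz} gives $\gamma_1=\gamma_2$ a.e.\ in $\Rn$. Now $T_1^*=T_2^*$, and this operator is injective on $X$ by the same lemma. Proposition \ref{dual} with $g=h=0$ shows that $E_1=E_2$ on $X$. Hence $\int_\Omega(q_1-q_2)|f|^p=0$ for all $f\in C_c^\infty(\Omega)$, and $q_1=q_2$.
\end{proof}

\section{Anisotropic kernels}\label{sec3}

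In this section $W=\Omega_e$ and $\Omega$ has Lipschitz boundary. This is used only to ensure that $|\partial\Omega|=0$ and $\overline{\Omega_e}=\Rn\setminus\Omega$. We fix a ball $B$ with $\overline B\subset\Omega_e$, and define measures on $\Omega$ by
\[
d\mu_j:=T_j1_B\,dx .
\]
Their densities lie between two positive constants. If $p\neq 2$ and $\Lambda_1=\Lambda_2$ on $\Omega_e$, then Proposition \ref{ext} gives
\begin{equation}\label{mass}
\int_\Omega T_1b\,dx=\int_Wb\,\kappa_1\,dy=\int_\Omega T_2b\,dx\qquad\text{for all }b\in\Lc .
\end{equation}
In particular, $\mu_1(\Omega)=\mu_2(\Omega)$.

\subsection{Measurable kernels}
The result of this subsection is the following.

\begin{theorem}\label{aniso}
Let $p\ne2$, let $K_1,K_2\in\K$, and let $q_1,q_2$ be potentials. Assume that $K_1$ is antilocal on $\Omega_e$. Then $\Lambda_1=\Lambda_2$ on $\Omega_e$ if and only if there is a bi-Lipschitz homeomorphism $\Psi$ of $\Rn$, equal to the identity outside $\Omega$, such that \eqref{gauge} holds almost everywhere.
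\end{theorem}

In Lemmas \ref{S}--\ref{push} we work under the hypotheses of the theorem and assume that $\Lambda_1=\Lambda_2$ on $\Omega_e$. For $f\in X$ we set
\[
\A(f):=\{w\in X:\ T_2^*w=T_1^*f\},\qquad N:=\A(0).
\]
Since $K_1$ is antilocal, $T_1^*$ is injective on $X$. Proposition \ref{dual} therefore says that every $w\in X$ belongs to $\A(f)$ for exactly one $f\in X$, which we denote by $Pw$, and that
\begin{equation}\label{star}
G_1^{g,h}(f)=\min_{w\in\A(f)}G_2^{g,h}(w)\qquad\text{for all }f\in X\text{ and }g,h\in\Lc .
\end{equation}
Let $Sf$ be the unique minimizer of $E_2$ on $\A(f)$. The key point is that the minimizer in \eqref{star} does not depend on the datum.

\begin{lemma}\label{S}
For all $f\in X$, $g\in\Lc$ and $w\in N$ we have
\begin{gather}
E_2(Sf)=E_1(f),\qquad I_2(Sf,g)=I_1(f,g),\label{S1}\\
\langle E_2'(Sf),w\rangle=0,\qquad \iint\big[J(Sf(x)-g(y))-J(Sf(x))\big]w(x)K_2(x,y)\,dx\,dy=0 .\label{S2}
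\end{gather}
If $f_k\to f$ in $X$, then $Sf_k\rightharpoonup Sf$ in $X$. Moreover $Sv_{1,b}=v_{2,b}$ for every $b\in\Lc$.
\end{lemma}

\begin{proof}
Let $\bar w$ minimize $G_2^{g,0}$ on $\A(f)$. By \eqref{star},
\[
E_2(\bar w)\ge E_1(f),\qquad G_2^{g,g}(\bar w)\ge G_1^{g,g}(f).
\]
Since $G^{g,0}=\frac12(E+G^{g,g})$, the average of these two inequalities is an equality, again by \eqref{star}. So both are equalities. Hence $\bar w=Sf$, and this function minimizes both $E_2$ and $E_2+I_2(\cdot,g)$ on $\A(f)=Sf+N$. This proves \eqref{S1}, and differentiation in the direction $w$ proves \eqref{S2}.

If $f_k\to f$, then $Sf_k$ is bounded in $X$ by \eqref{S1}. Any weak limit point lies in $\A(f)$ and has energy at most $E_1(f)$, so it is $Sf$. Finally, for $f=v_{1,b}$,
\[
E_2(Sf)-\int_\Omega Sf\,T_2b\,dx=E_1(f)-\int_\Omega f\,T_1b\,dx=m_1(0,0,b)=m_2(0,0,b),
\]
so $Sf=v_{2,b}$.
\end{proof}

Let $\V:=\{v_{1,b}:\ b\in\Lc\}$. For $f\in\V$ both $f$ and $Sf$ are bounded, so we can expand \eqref{S1} and \eqref{S2} for data of large amplitude.

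\begin{lemma}\label{moments}
If $f\in\V$, then $(Sf)^2\in\A(f^2)$, and
\begin{equation}\label{orth}
\int_\Omega Sf\,w\,d\mu_2=\int_\Omega(Sf)^2w\,d\mu_2=0\qquad\text{for all }w\in N .
\end{equation}
In particular, $\|Sf\|_{L^2(\mu_2)}=\|f\|_{L^2(\mu_1)}$.
\end{lemma}

\begin{proof}
Let $c_k:=\binom{p-1}{k}$, and note that $c_1\ne0$ and $c_2\ne0$. Take $g=t1_A$ in \eqref{S1}, where $A$ is measurable and relatively compact in $W$, and differentiate in $t$. For $t>|a|$,
\[
\partial_tF(a,t)=(t-a)^{p-1}-t^{p-1}=\sum_{k\ge1}c_k(-a)^kt^{p-1-k}.
\]
Comparing the terms with $k=2$, we get $\int_\Omega(Sf)^2\,T_21_A=\int_\Omega f^2\,T_11_A$. As $A$ is arbitrary, this means that $(Sf)^2\in\A(f^2)$. The choice $A=B$ gives the equality of the norms.

Now take $g=t1_B$ in \eqref{S2}. We find that $\int_\Omega J(Sf-t)w\,d\mu_2$ is equal to a constant $c$ for all $t\in\R$. Put $M_k:=\int_\Omega(Sf)^kw\,d\mu_2$. Using the values $-t$ and $t$, with $t>\|Sf\|_\infty$, we obtain
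\[
\sum_{k\ge0}c_kM_kt^{p-1-k}=c,\qquad\sum_{k\ge0}(-1)^kc_kM_kt^{p-1-k}=-c .
\]
Adding the two identities shows that $c_kM_k=0$ for all even $k$, so $M_0=M_2=0$. If $M_1\ne0$, the first series is asymptotic to $c_1M_1t^{p-2}$ as $t\to\infty$. Since $p\ne2$, it cannot then be constant. Hence $M_1=0$.
\end{proof}

\begin{lemma}\label{comp}
There are a Borel map $\Psi:\Omega\to\Omega$ and a Borel function $\rho$ on $\Omega$, lying between two positive constants, such that $Sf=f\circ\Psi$ for all $f\in X$ and
\begin{equation}\label{P}
\int_\Omega(h\circ\Psi)\rho\,dx=\int_\Omega h\,dx,\qquad\int_\Omega w\,(h\circ\Psi)\rho\,dx=\int_\Omega(Pw)\,h\,dx
\end{equation}
for all bounded Borel functions $h$ and all $w\in X$.
\end{lemma}

\begin{proof}
Let $f\in X\cap L^\infty$. By Theorem \ref{runge} there are $f_k\in\V$ converging to $f$ in $X$ and in $L^2$. By Lemmas \ref{S} and \ref{moments}, $Sf_k\rightharpoonup Sf$ in $L^2(\mu_2)$. Hence $\|Sf\|_{L^2(\mu_2)}\le\|f\|_{L^2(\mu_1)}$, and $Sf$ is orthogonal in $L^2(\mu_2)$ to $N\cap L^2$.

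The difference of two elements of $\A(f)\cap L^2$ lies in $N\cap L^2$. So $Sf$ is the only element of $\A(f)\cap L^2$ orthogonal to $N\cap L^2$. This characterization shows that $S$ is linear on $X\cap L^\infty$. Together with Lemma \ref{moments}, it also shows that $S(f^2)=(Sf)^2$ for $f\in\V$.

The restriction of $S$ to $X\cap L^\infty$ extends to a linear contraction $U:L^2(\mu_1)\to L^2(\mu_2)$. By Theorem \ref{runge}, $\V$ is dense in $L^r(\Omega)$ for every $r<\infty$. It follows that $U$ is an isometry and that $U(f^2)=(Uf)^2$ for all $f\in L^4$. In particular $U$ preserves positivity and, by polarization, it is multiplicative on $L^\infty$. The function $U1$ is equal to its square, so it is the indicator function of a set of $\mu_2$-measure $\mu_1(\Omega)$. By \eqref{mass}, $U1=1$. Thus $U$ maps $L^\infty$ into $L^\infty$.

Let $\Psi:=(Ux_1,\dots,Ux_n)$, where $x_i$ are the coordinate functions. For every polynomial $Q$ we have $UQ=Q\circ\Psi$ and
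\[
\int_\Omega Q\circ\Psi\,d\mu_2=\int_\Omega UQ\;U1\,d\mu_2=\int_\Omega Q\,d\mu_1 .
\]
So $\Psi$ pushes $\mu_2$ forward to $\mu_1$, and after a change on a null set it takes values in $\Omega$. By density, $Uf=f\circ\Psi$ for all $f\in L^2$. Thus $Sf=f\circ\Psi$ for $f\in C_c^\infty(\Omega)$, and the continuity property in Lemma \ref{S} extends this to all $f\in X$.

Put $\rho:=T_21_B/\big((T_11_B)\circ\Psi\big)$. The first identity in \eqref{P} restates that $\Psi$ pushes $\mu_2$ forward to $\mu_1$. For $w\in X$ we have $w-(Pw)\circ\Psi\in N$. So \eqref{orth} gives
\[
\int_\Omega w\,(f\circ\Psi)\,d\mu_2=\int_\Omega(Pw)f\,d\mu_1
\]
for all $f\in\V$, and by density for all $f\in L^{p'}$. The choice $f=h/T_11_B$ gives the second identity.
\end{proof}

We extend $\Psi$ by the identity, and $\rho$ by $1$, outside $\Omega$. By \eqref{P},
\begin{equation}\label{vol}
C^{-1}|A|\le|\Psi^{-1}(A)|\le C|A|\qquad\text{for all Borel sets }A\subset\Rn .
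\end{equation}

\begin{lemma}\label{push}
For a.e.\ $x\in\Rn$, the identity
\begin{equation}\label{jump}
\int_{\Psi^{-1}(A)}K_2(x,y)\,dy=\rho(x)\int_AK_1(\Psi(x),z)\,dz
\end{equation}
holds for all Borel sets $A\subset\Rn\setminus\{\Psi(x)\}$.
\end{lemma}

\begin{proof}
Take $h=T_1b$ in the second identity in \eqref{P}. Since $\int(Pw)T_1b=\int w\,T_2b$ for all $w\in X$, we get $T_2b=\rho\cdot(T_1b)\circ\Psi$ for all $b\in\Lc$. Hence
\[
K_2(x,y)=\rho(x)K_1(\Psi(x),y)\qquad\text{for a.e. }(x,y)\in\Omega\times\Omega_e .
\]
Also $K_1=K_2$ a.e.\ in $\Omega_e\times\Omega_e$, by Proposition \ref{ext}. These two facts, the symmetry of the kernels and the first identity in \eqref{P} prove \eqref{jump} when $x\in\Omega_e$, and also when $x\in\Omega$ and $A\cap\Omega=\emptyset$.

It remains to treat $x\in\Omega$ and $A\subset\Omega$. Let $f,\chi\in C_c^\infty(\Omega)$ be nonnegative with disjoint supports. For $\eta\in C_c^\infty(\Omega)$ put $w:=\eta\cdot(\chi\circ\Psi)\in X$. We have $w-SPw\in N$, the map $S$ is linear, and $E_2\circ S=E_1$. So \eqref{S2} gives
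\[
\langle E_2'(Sf),w\rangle=\langle E_2'(Sf),SPw\rangle=\langle E_1'(f),Pw\rangle .
\]
Clearly $w\,Sf=0$. By \eqref{P}, $Pw$ vanishes outside $\supp\chi$, so $f\,Pw=0$ as well. We compute both sides with \eqref{split}, and we rewrite the right-hand side with \eqref{P}, applied to the bounded function $h=1_{\supp\chi}\int J(f(z))K_1(\cdot,z)\,dz$. As $\eta$ is arbitrary, we obtain
\[
\int_\Omega J\big(f(\Psi(y))\big)K_2(x,y)\,dy=\rho(x)\int_\Omega J(f(z))K_1(\Psi(x),z)\,dz
\]
for a.e.\ $x$ such that $\chi(\Psi(x))>0$.

Let $R,R'$ be open boxes with rational vertices and with disjoint closures contained in $\Omega$. Take $\chi>0$ on $R'$ with support disjoint from $\overline R$, and let $f$ increase to $1_R$ along a sequence. This proves \eqref{jump} for $A=R$ and a.e.\ $x\in\Psi^{-1}(R')$. There are countably many such pairs of boxes. So, for a.e.\ $x\in\Omega$, the two measures in \eqref{jump} are finite and equal on all rational boxes with closure in $\Omega\setminus\{\Psi(x)\}$. They therefore coincide on $\Omega\setminus\{\Psi(x)\}$.
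\end{proof}

So far $\Psi$ is only measurable, and it is not known to be injective. The singularity of the kernels now gives both its regularity and its injectivity.

\begin{proof}[Proof of Theorem \ref{aniso}]
If \eqref{gauge} holds, then $u\mapsto u\circ\Psi$ maps $X$ onto itself, fixes every element of $C_c^\infty(\Omega_e)$, and satisfies $E_2(u\circ\Psi)=E_1(u)$. Hence $\Lambda_1=\Lambda_2$ on $\Omega_e$.

Conversely, let $\Lambda_1=\Lambda_2$ on $\Omega_e$, and let $\Psi$ and $\rho$ be as above. Call $x$ \emph{good} if the conclusion of Lemma \ref{push} holds at $x$.

\smallskip
\emph{Step 1: $\Psi$ is Lipschitz.} Let $x$ be good and $r,L>0$. We use \eqref{jump} with $A=\{z:|z-\Psi(x)|>Lr\}$. Since $K_2(x,\cdot)\ge cr^{-n-sp}$ on $B_{2r}(x)$, we find
\[
\big|\{y\in B_{2r}(x):\ |\Psi(y)-\Psi(x)|>Lr\}\big|\le Cr^{n+sp}(Lr)^{-sp}=CL^{-sp}r^n .
\]
Fix $L$ so that the right-hand side is less than $|B_r|/2$. If $x,x'$ are good and $r=|x-x'|>0$, then some $y\in B_r(x)\subset B_{2r}(x)\cap B_{2r}(x')$ lies outside both exceptional sets. Hence $|\Psi(x)-\Psi(x')|\le2L|x-x'|$. From now on $\Psi$ denotes the Lipschitz representative. It is the identity outside $\Omega$, and \eqref{vol} and \eqref{jump} are unaffected.

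\smallskip
\emph{Step 2: $\Psi$ is open and has finite fibres.} Let $x$ be good, $z\ne\Psi(x)$, and $A=B_\eps(z)$ with $\eps<|z-\Psi(x)|$. By \eqref{jump} and \eqref{vol},
\[
c\,|z-\Psi(x)|^{-n-sp}|A|\le\int_{\Psi^{-1}(A)}K_2(x,y)\,dy\le C\dist\big(x,\Psi^{-1}(A)\big)^{-n-sp}|A| .
\]
We let $\eps\to0$, and then we use the density of the good points. By compactness,
\begin{equation}\label{colip}
\text{for all }x,z\in\Rn\text{ there is }y\text{ with }\ \Psi(y)=z\ \text{ and }\ |y-x|\le C|z-\Psi(x)| .
\end{equation}
So $\Psi$ is open and onto; it is a Lipschitz quotient map in the sense of \cite{BJLPS}. If $\Psi^{-1}(z)$ contains $M$ points, then for small $\eps$ the set $\Psi^{-1}(B_{2L\eps}(z))$ contains $M$ disjoint balls of radius $\eps$. By \eqref{vol}, $M\le C(2L)^n$.

\smallskip
\emph{Step 3: $\Psi$ is injective.} If $n=1$, a continuous open map is strictly monotone. If $n\ge2$, we use the theorem of \v Cernavski\u\i\ and V\"ais\"al\"a (see \cite{Vai} and \cite[Section I.4]{Ric}): the local degree of a continuous open map $\Rn\to\Rn$ with discrete fibres is either at least $1$ at every point, or at most $-1$ at every point. The sum of the local degrees of $\Psi$ over a fibre is its degree on a large ball. This is $1$, because $\Psi$ is the identity outside $\Omega$. Thus every fibre is a single point.

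\smallskip
By \eqref{colip}, $\Psi^{-1}$ is Lipschitz. The first identity in \eqref{P} and the change of variables formula give $\rho=|\det D\Psi|$ a.e. Changing variables in \eqref{jump}, we obtain the formula for $K_2$ in \eqref{gauge}. The double integrals in $E_2(f\circ\Psi)=E_1(f)$ therefore cancel, and we are left with
\[
\int_\Omega\big(q_2-\rho\cdot(q_1\circ\Psi)\big)|f\circ\Psi|^p\,dx=0\qquad\text{for all }f\in C_c^\infty(\Omega).
\]
This gives the formula for $q_2$.
\end{proof}

\begin{remark}\label{linear}
Theorem \ref{aniso} is false for $p=2$, already for $K_1=|x-y|^{-n-2s}$ and $q_1=q_2=0$. Let $\eta\in C_c^\infty(\Omega)$ be nonzero with $\int\eta=0$. The function $\zeta:=E_1'(\eta)$ is a multiple of $(-\Delta)^s\eta$, so $\int\zeta=0$ and $|\zeta(x)|\le C(1+|x|)^{-n-2s}$. For small $\eps>0$ the kernel
\[
K_2(x,y):=K_1(x,y)-\eps\big(\eta(x)\zeta(y)+\zeta(x)\eta(y)\big)-2\eps^2E_1(\eta)\,\eta(x)\eta(y)
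\]
belongs to $\K$. Expanding the squares, one finds $E_2(u)=E_1\big(u+\eps\eta\int u\eta\big)$. The linear map $u\mapsto u+\eps\eta\int u\eta$ is a bijection of $X$ and fixes every element of $C_c^\infty(\Omega_e)$, so $\Lambda_1=\Lambda_2$ on $\Omega_e$. On the other hand, for $x\in\Omega$ and $y\in\Omega_e$,
\[
K_2(x,y)=|x-y|^{-n-2s}+\eps\eta(x)\int_\Omega\eta(z)|z-y|^{-n-2s}\,dz .
\]
If $\eta(x)\ne0$, Lemma \ref{riesz} shows that this function of $y$ is not a multiple of $|x'-y|^{-n-2s}$ for any $x'\in\Omega$. Hence \eqref{gauge} fails.
\end{remark}

\subsection{Riemannian kernels}
For $p>2$, an oscillating datum that is large compared with the solution in $\Omega$ carries almost all the weight in \eqref{mean}. In the limit the points of $\Omega$ no longer interact. The limiting problem is minimized by a multiple of the quotient $Tb/T(g^{p-2})$, whose numerator and denominator are both at our disposal. The next expansion records the corresponding energy.

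\begin{proposition}\label{expansion}
Let $p>2$ and $K\in\K$. Let $g,b\in\Lc$, with $g\ge0$ and $g\not\equiv0$. Then
\[
m(g,-g,\eps b)=-\frac{\eps^2}{2(p-1)}\int_\Omega\frac{(Tb)^2}{T(g^{p-2})}\,dx+o(\eps^2)\qquad\text{as }\eps\to0^+ .
\]
\end{proposition}

\begin{proof}
Substituting $v=\eps w$ in \eqref{convex}, we have
\[
\eps^{-2}m(g,-g,\eps b)=\min_{w\in X}\Big(\eps^{p-2}E_D(w)+\int_\Omega\big(Q_\eps(x,w(x))-w\,Tb\big)\,dx\Big),
\]
where
\[
Q_\eps(x,a):=\frac1{2p\eps^2}\int_D\big(|g(y)+\eps a|^p+|g(y)-\eps a|^p-2g(y)^p\big)K(x,y)\,dy .
\]
Let $\omega:=T(g^{p-2})$, which lies between two positive constants. By Taylor's formula, $Q_\eps(x,a)\to\frac{p-1}2\omega(x)a^2$, uniformly for $x\in\Omega$ and bounded $a$. Testing with a fixed $w\in C_c^\infty(\Omega)$, and then letting $w\to Tb/((p-1)\omega)$ in $L^2$, we get the upper bound.

For the lower bound we discard $E_D\ge0$ and minimize the integrand at each $x$. By \eqref{clark} and the inequality $(t^2+a^2)^{p/2}\ge|t|^p+\frac p2|t|^{p-2}a^2$, we have $Q_\eps(x,a)\ge\frac12\omega(x)a^2$. So the pointwise minimizers are bounded, uniformly in $x$ and $\eps$. The pointwise minima therefore converge uniformly to $-(Tb)^2/(2(p-1)\omega)$.
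\end{proof}

\begin{theorem}\label{riem}
Let $p>2$. Let $\gm_1,\gm_2$ be smooth Riemannian metrics on $\Rn$, uniformly equivalent to the Euclidean metric and equal to each other in $\Omega_e$. Let $K_j=K_{\gm_j}$ and $q_j=0$. If $\Lambda_1=\Lambda_2$ on $\Omega_e$, then $\gm_2=\Psi^*\gm_1$ for a diffeomorphism $\Psi$ of $\Rn$ equal to the identity outside $\Omega$.
\end{theorem}

\begin{proof}
Write $d_j:=d_{\gm_j}$. We first recover the family of distance functions restricted to $B$. Define continuous maps $k_j:\overline\Omega\to L^2(B)$ by $k_j(x):=K_j(x,\cdot)/T_j1_B(x)$. For $b\in L^\infty(B)$ let
\[
\xi_j(x):=\int_Bk_j(x)\,b\,dy=\frac{T_jb(x)}{T_j1_B(x)}.
\]
We use \eqref{meq} and Proposition \ref{expansion} with $g^{p-2}=1_B-\tau b$, for small $|\tau|$. This gives
\[
\int_\Omega\frac{\xi_1^2}{1-\tau\xi_1}\,d\mu_1=\int_\Omega\frac{\xi_2^2}{1-\tau\xi_2}\,d\mu_2 .
\]
Expanding in $\tau$, we get $\int\xi_1^l\,d\mu_1=\int\xi_2^l\,d\mu_2$ for all $l\ge2$. For $l=0,1$ this follows from \eqref{mass}. Hence $\int e^{i\xi_1}d\mu_1=\int e^{i\xi_2}d\mu_2$. Since $L^\infty(B)$ is dense in $L^2(B)$, the push-forwards of $\mu_1$ by $k_1$ and of $\mu_2$ by $k_2$ have the same characteristic functional, and so they coincide. Comparing their supports, we find $k_1(\overline\Omega)=k_2(\overline\Omega)$.

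If $k_2(x)=k_1(x')$, then $d_2(x,\cdot)=c\,d_1(x',\cdot)$ in $B$ for some $c>0$. Both distance functions have unit gradient a.e.\ in $B$, where the two metrics agree, so $c=1$. For $x\in\Omega_e$, Proposition \ref{ext} gives directly $d_2(x,\cdot)=d_1(x,\cdot)$ in $B$. Thus the maps
\[
R_j:\Rn\to C(\overline B),\qquad R_j(x):=d_j(x,\cdot),
\]
have the same image, and they agree on $\Omega_e$.

The rest is the known reconstruction of a metric from its distance functions \cite{KKL,HLOS}, which we recall. The cut locus of a point is closed and has measure zero. If $y\ne x$ is not in the cut locus of $x$, then $x=\exp_y(-d_j(x,y)\nabla_yd_j(x,y))$. Hence $R_j$ is injective. It is also continuous and proper. So $\Psi:=R_1^{-1}\circ R_2$ is a homeomorphism of $\Rn$, equal to the identity outside $\Omega$, and
\begin{equation}\label{dist}
d_2(x,y)=d_1(\Psi(x),y)\qquad\text{for all }x\in\Rn,\ y\in B .
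\end{equation}
Fix $x$, and let $B'$ be obtained from $B$ by removing $x$, $\Psi(x)$ and their cut loci for $\gm_2$ and $\gm_1$, respectively. As $y$ varies in the nonempty open set $B'$, the differentials of $d_1(\cdot,y)$ at $\Psi(x)$ fill a nonempty open subset $\Sigma$ of the $\gm_1$-unit cotangent sphere. So $n$ of these functions are smooth coordinates near $\Psi(x)$, and \eqref{dist} shows that $\Psi$ is smooth near $x$. Differentiating \eqref{dist}, we see that the transpose of $D\Psi(x)$ maps $\Sigma$ into the $\gm_2$-unit cotangent sphere at $x$. Two quadratic forms that agree on an open cone are equal. Hence $D\Psi(x)$ is an isometry, and the proof is complete.
\end{proof}

\appendix
\section{Useful facts}\label{app}

The first lemma goes back to M.~Riesz \cite{Riesz}.

\begin{lemma}\label{riesz}
Let $\alpha>n$, and let $\nu$ be a signed Radon measure on $\Rn$ that vanishes on an open ball $B$ and satisfies $\int(1+|z|)^{-\alpha}\,d|\nu|<\infty$. If $\int|z-y|^{-\alpha}\,d\nu(z)=0$ for a.e.\ $y\in B$, then $\nu=0$.
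\end{lemma}

\begin{proof}
Assume that $B$ is centred at $0$. The integral is a smooth function of $y\in B$. We claim that
\[
\int(z-y)^\beta|z-y|^{-\alpha-2k}\,d\nu(z)=0\qquad\text{for }y\in B,
\]
for all multi-indices $\beta$ and all integers $k\ge|\beta|$. For $\beta=0$ this follows from $\Delta|y|^{-a}=a(a+2-n)|y|^{-a-2}$. The general case follows by induction on $|\beta|$, differentiating in $y$. Now take $y=0$ and $k=|\beta|$. We find that all the moments of the push-forward of $|z|^{-\alpha}\nu$ under $z\mapsto z/|z|^2$ vanish. This measure is finite and has compact support, so it is zero.
\end{proof}

We give $\K$ the distance $\big\||x-y|^{n+sp}(K-K')\big\|_{L^\infty}$. It is then an open subset of a Banach space.

\begin{proposition}\label{generic}
Let $W\subset\Omega_e$ be open, and let $B$ be a ball with $\overline B\subset W$.
\begin{enumerate}
\item[(i)] If $K(x,y)=a(x)\tilde a(y)|x-y|^{-n-sp}$ on $\Omega\times B$, with $a$ and $\tilde a$ between two positive constants, then $K$ is antilocal on $W$.
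\item[(ii)] The kernels that are antilocal on $W$ form a dense $G_\delta$ subset of $\K$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) If $f\in L^1(\Omega)$ annihilates the range of $T$, then Lemma \ref{riesz} applied to $af\,dx$ gives $f=0$. We conclude by the Hahn--Banach theorem.

(ii) For $f\in L^\infty(\Omega)$ and $r\in\mathbb N$, let $\mathcal U$ be the set of kernels such that $\|Tb-f\|_{L^r(\Omega)}<1/r$ for some $b\in\Lc$. This set is open. The antilocal kernels are the intersection of these sets over all $r$ and all restrictions $f$ to $\Omega$ of polynomials with rational coefficients. By Baire's theorem it is enough to show that $\mathcal U$ is dense.

Given $K$, let $b_k(y):=1_B(y)\sgn\cos(ky_1)$. Then $Tb_k\to0$ pointwise and boundedly. For small $\delta>0$, the kernel
\[
K'(x,y):=K(x,y)+\delta\big(f(x)b_k(y)+b_k(x)f(y)\big)
\]
lies in $\K$, at distance at most $C\delta$ from $K$, with $C$ independent of $k$. Its operator satisfies $T'b_k=Tb_k+\delta|B|f$. Taking $b=b_k/(\delta|B|)$, we see that $K'\in\mathcal U$ for large $k$.
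\end{proof}

\begin{lemma}\label{bounded}
There are $r_0\in(p',\infty)$ and $C>0$ such that, if $v\in X$ and $E'(v)=h\in L^{r_0}(\Omega)$, then $\|v\|_{L^\infty}\le C\|h\|_{L^{r_0}}^{1/(p-1)}$.
\end{lemma}

\begin{proof}
Choose $r_0>p'$ with $p_*(1-1/r_0)>p$, and assume by homogeneity that $\|h\|_{L^{r_0}}\le1$. Let $A_k:=\{v>k\}$ for $k\ge0$. Testing with $(v-k)_+$, and using the Sobolev and H\"older inequalities, we get
\[
\|(v-k)_+\|_{L^{p_*}}^{p-1}\le C|A_k|^{1-1/r_0-1/p_*}.
\]
So $|A_l|\le C(l-k)^{-p_*}|A_k|^\beta$ for $l>k$, where $\beta=\big(p_*(1-1/r_0)-1\big)/(p-1)>1$. Stampacchia's iteration gives $v\le C$. The same argument applies to $-v$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AP} K. Astala, L. P\"aiv\"arinta, \emph{Calder\'on's inverse conductivity problem in the plane}, Ann. of Math. 163 (2006), 265--299.

\bibitem{BJLPS} S. Bates, W. B. Johnson, J. Lindenstrauss, D. Preiss, G. Schechtman, \emph{Affine approximation of Lipschitz functions and nonlinear quotients}, Geom. Funct. Anal. 9 (1999), 1092--1127.

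\bibitem{BS} C. Bucur, M. Squassina, \emph{An asymptotic expansion for the fractional $p$-Laplacian and for gradient-dependent nonlocal operators}, Commun. Contemp. Math. 24 (2022).

\bibitem{Cal} A. P. Calder\'on, \emph{On an inverse boundary value problem}, Seminar on Numerical Analysis and its Applications to Continuum Physics, Soc. Brasil. Mat., Rio de Janeiro, 1980, 65--73.

\bibitem{CF} C. I. C\^arstea, A. Feizmohammadi, \emph{Two uniqueness results in the inverse boundary value problem for the weighted $p$-Laplace equation}, preprint, 2024.

\bibitem{Covi} G. Covi, \emph{Inverse problems for a fractional conductivity equation}, Nonlinear Anal. 193 (2020), 111418.

\bibitem{CRZ} G. Covi, J. Railo, P. Zimmermann, \emph{The global inverse fractional conductivity problem}, preprint, 2022.

\bibitem{DPV} E. Di Nezza, G. Palatucci, E. Valdinoci, \emph{Hitchhiker's guide to the fractional Sobolev spaces}, Bull. Sci. Math. 136 (2012), 521--573.

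\bibitem{DSV} S. Dipierro, O. Savin, E. Valdinoci, \emph{All functions are locally $s$-harmonic up to a small error}, J. Eur. Math. Soc. 19 (2017), 957--966.

\bibitem{FGKRSU} A. Feizmohammadi, T. Ghosh, K. Krupchyk, A. R\"uland, J. Sj\"ostrand, G. Uhlmann, \emph{Fractional anisotropic Calder\'on problem with external data}, preprint, 2025.

\bibitem{GSU} T. Ghosh, M. Salo, G. Uhlmann, \emph{The Calder\'on problem for the fractional Schr\"odinger equation}, Anal. PDE 13 (2020), 455--475.

\bibitem{Grube} F. Grube, \emph{A strong-type unique continuation principle for the fractional $p$-Laplacian}, arXiv:2604.18571.

\bibitem{HLOS} T. Helin, M. Lassas, L. Oksanen, T. Saksala, \emph{Correlation based passive imaging with a white noise source}, J. Math. Pures Appl. 116 (2018), 132--160.

\bibitem{KLZ} M. Kar, Y.-H. Lin, P. Zimmermann, \emph{Determining coefficients for a fractional $p$-Laplace equation from exterior measurements}, J. Differential Equations 406 (2024), 338--365.

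\bibitem{KKL} A. Katchalov, Y. Kurylev, M. Lassas, \emph{Inverse Boundary Spectral Problems}, Chapman \& Hall/CRC, 2001.

\bibitem{Lam} J. Lamperti, \emph{On the isometries of certain function-spaces}, Pacific J. Math. 8 (1958), 459--466.

\bibitem{RZ} J. Railo, P. Zimmermann, \emph{Low regularity theory for the inverse fractional conductivity problem}, Nonlinear Anal. 239 (2024).

\bibitem{Ric} S. Rickman, \emph{Quasiregular Mappings}, Springer, 1993.

\bibitem{Riesz} M. Riesz, \emph{Int\'egrales de Riemann--Liouville et potentiels}, Acta Sci. Math. (Szeged) 9 (1938), 1--42.

\bibitem{Rud} W. Rudin, \emph{$L^p$-isometries and equimeasurability}, Indiana Univ. Math. J. 25 (1976), 215--228.

\bibitem{SZ} M. Salo, X. Zhong, \emph{An inverse problem for the $p$-Laplacian: boundary determination}, SIAM J. Math. Anal. 44 (2012), 2474--2495.

\bibitem{SU} J. Sylvester, G. Uhlmann, \emph{A global uniqueness theorem for an inverse boundary value problem}, Ann. of Math. 125 (1987), 153--169.

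\bibitem{Vai} J. V\"ais\"al\"a, \emph{Discrete open mappings on manifolds}, Ann. Acad. Sci. Fenn. Ser. A I 392 (1966), 1--10.

\end{thebibliography}

\end{document}
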